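\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{dfnplain}{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\kk}{\Bbbk}
\newcommand{\sO}{\mathscr O}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sS}{\mathscr S}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\mathrm v}
\newcommand{\Wb}{\overline W}
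\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Frac}{Frac}

\title[Differential forms in large characteristic]
{Differential forms on log canonical spaces\\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ there is a number $p_0(n)$ with the following property. If $(X,D)$ is an $n$-dimensional log canonical pair over a perfect field of characteristic $p>p_0(n)$, then its reflexive logarithmic forms of all degrees extend with logarithmic poles to any log resolution. This carries Graf's theorem for surfaces over to arbitrary dimension. The bound is not explicit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A differential form on the smooth locus of a normal variety defines a rational form on every birational model. The extension problem asks how bad its poles can be. We follow the terminology of \cite{Gra21}.

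\begin{dfnplain}[Logarithmic extension]
A pair $(X,D)$ over a perfect field \emph{satisfies the Logarithmic Extension Theorem} if
\[ \pi_*\Omega_Y^{[q]}(\log E)=\Omega_X^{[q]}(\log\lfloor D\rfloor) \]
for all $q$ and all proper birational morphisms $\pi\colon Y\to X$ with $Y$ normal. Here $E$ is the sum of $\pi_*^{-1}\lfloor D\rfloor$ and the exceptional prime divisors. If a log resolution exists, it is enough to test this on one log resolution.
\end{dfnplain}

Complex log canonical pairs have this property \cite{GKKP11}. In characteristic $p>0$, the closest earlier results are the following.
\begin{itemize}
\item Graf proved it for log canonical surface pairs when $p\ge7$ \cite[Thm.~1.2]{Gra21}.
\item Kawakami and Sato proved it in codimension two for log canonical pairs when $p\ge7$. Using the Cartier operator criterion of \cite{Kaw22}, they also treated one-forms on klt threefolds when $p>41$, and one-forms on strongly $F$-regular varieties \cite{KS25}.
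\item Under hypotheses on the Frobenius there are further results \cite{Kaw26a,Kaw26b,KW26}. For example, $(n-1)$-forms extend on $F$-pure $n$-folds, while extension in intermediate degrees can fail on them if $n\ge2p-1$ \cite[Thms.~A and D]{Kaw26b}.
\end{itemize}
Our main result covers log canonical pairs of every dimension and forms of every degree.

\begin{thm}[Logarithmic Extension in large characteristic]\label{main}
For every $n$ there is a number $p_0(n)$ such that the following holds. Let $(X,D)$ be an $n$-dimensional log canonical pair over a perfect field of characteristic $p>p_0(n)$, admitting a log resolution. Then $(X,D)$ satisfies the Logarithmic Extension Theorem.
\end{thm}

The bound is independent of the resolution, the Cartier index and the coefficients of $D$. The singularities in question do not form a bounded family, so the theorem is not obtained by spreading out the complex case.

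\subsection*{Further results in this paper}

Log resolutions exist in codimension three, which gives an unconditional statement.

\begin{cor}[Extension in codimension three]\label{codim}
Every $n$-dimensional log canonical pair over a perfect field of characteristic $p>p_0(n)$ satisfies the Logarithmic Extension Theorem outside a closed subset of codimension at least four.
\end{cor}

We also obtain a result of Bogomolov--Sommese type. It applies in particular to smooth Fano and Calabi--Yau varieties. For surfaces, compare \cite{Kaw21}.

\begin{thm}[Big subsheaves of differentials]\label{global}
Let $(X,D)$ be a reduced projective snc pair of dimension $n\ge1$ over an algebraically closed field of characteristic $p>p_0(n)$. If $\Omega^q_X(\log D)$ contains a big line bundle $\sO_X(L)$, then
\[ \vol(K_X+D+sL)>\vol(sL)\qquad\text{for some }s>0. \]
In particular, $-(K_X+D)$ is not pseudoeffective.
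\end{thm}

\subsection*{Sharpness of results}

The number $p_0(n)$ must grow with $n$, because there are counterexamples with log resolutions whenever $n\ge p-1$ \cite[Thm.~1.6]{Gra21}. Logarithmic poles are needed in every characteristic, even on klt surfaces \cite[Ex.~10.2]{Gra21}.

Theorem~\ref{main} has two limitations. First, the proof gives no value for $p_0(n)$. It does not recover Graf's sharp bound for surfaces, and it does not decide the conjecture about dimensions $n\le p-2$ stated in \cite{Gra21}. Second, we assume that a log resolution exists. A proof of resolution of singularities for $p$ large in terms of the dimension has recently been sketched in \cite{JS26}. We do not rely on it. Any such theorem that supplies log resolutions removes our assumption, after enlarging $p_0(n)$.

\subsection*{Outline of proof}

As in \cite{Gra21}, we study the pole divisor $G$ of a form by restricting to its components $P$. We use no Minimal Model Program in positive characteristic. Instead we study the restrictions to $P$ of the systems $|a(K_Y+E)-bG|$. Section~\ref{sec:systems} lists their formal properties and states a lower bound for their volumes, Theorem~\ref{growth}. Section~\ref{sec:main} shows that this bound contradicts log canonicity. The bound itself is proved by contradiction, in three steps.

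\subsubsection*{Step 1: Bounded fibres}
Counterexamples with $p\to\infty$ carry fibrations with birationally bounded fibres (Section~\ref{sec:fibration}). We use Newton--Okounkov bodies \cite{KK12} at the generic point. The models in characteristic zero are the differentiation method of \cite{EKL95}, the fibrations of \cite{HK03} and the successive minima of \cite{AI20,FL25}. The trace of Frobenius replaces vanishing theorems, as in \cite{MS14}.

\subsubsection*{Step 2: Lifting sections}
Adjoint sections on the fibre lift, and they may have poles along certain divisors (Section~\ref{sec:lifting}).

\subsubsection*{Step 3: Characteristic zero}
The fibres have a limit in characteristic zero. There, results of \cite{CP19,Gra15} produce many twisted log pluricanonical sections. We lift them by an iteration modelled on \cite{Siu98,Pau07}, and find that there are too many (Section~\ref{sec:growth}). Separating the boundary components is an idea from \cite{HM10}. The use of toroidal valuations over a bounded model follows \cite{HMX13}.

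\section{Notation and conventions}

\subsection*{Base field and pairs}
The field $k$ is algebraically closed of characteristic $p$. This is no restriction, since our statements can be checked after base change from a perfect field to its algebraic closure. Boundaries are $\Q$-divisors with coefficients in $[0,1]$. A log resolution is a proper birational morphism from a smooth variety such that the exceptional locus and the strict transform of the boundary together form an snc divisor.

\subsection*{Leading terms and the trace}
We write $\ee_i$ for the unit vectors and $\one=\sum\ee_i$. Exponents are ordered first by total degree and then lexicographically, with $\ee_1<\ee_2<\cdots$. The \emph{leading term} of a series is the term of least exponent.

For the module $\omega$ of top forms of a function field, the iterated Cartier operator gives maps $\Tr^e\colon\omega^{1+p^ea}\to\omega^{1+a}$. In local coordinates $u$ at a smooth point over an algebraically closed field,
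\begin{equation}\label{trace}
\Tr^e\big(c\,u^{p^e(\beta+\one)-\one}(\dd u)^{1+p^ea}\big)=c^{1/p^e}u^\beta(\dd u)^{1+a},
\end{equation}
and all other monomials map to zero. This rule preserves the order of exponents.

\subsection*{Semigroups}
We use two facts from \cite[\S1]{KK12}. Let $\Gamma$ be a semigroup generating the group $\Z^l$. If a lattice point $\gamma$ is interior to the closed cone spanned by $\Gamma$, then
\begin{equation}\label{semigroup}
\text{for each }\gamma'\in\Z^l,\qquad \gamma'+j\gamma\in\Gamma\quad\text{for }j\gg0.
\end{equation}
If moreover $\Gamma\subset\N_{>0}\times\N^{l-1}$, then the number of its points at level $j$, divided by $j^{l-1}$, tends to the Euclidean volume $|\cdot|$ of the slice of the cone at level one.

\subsection*{Linear systems}
Let $U\ne0$ be a finite-dimensional space of rational sections of a line bundle. We call $U$ \emph{birational} if its ratios generate the function field. Its \emph{degree} $\deg U$ is the top self-intersection of the line bundle it generates on a projective model where it is free. Products of spaces are spanned by products of elements.

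If $S\subset H^0(\sN)$ generates a line bundle $\sN$, the Koszul complex shows that
\begin{equation}\label{koszul}
S\cdot H^0(\sM)=H^0(\sM\otimes\sN)\quad\text{if }H^j(\sM\otimes\sN^{-j})=0\text{ for all }j\ge1.
\end{equation}

\section{Adjoint systems}\label{sec:systems}

Let $k\subset\kappa\subset\K$ be finitely generated fields, with $\kappa$ separably closed in $\K$. Put $N=\operatorname{trdeg}_k\K$ and assume $m=\operatorname{trdeg}_\kappa\K\ge1$. Let $\omega=\Omega^N_{\K/k}$, and fix $0\ne\tau\in\Omega^{N-r}_{\K/k}$. The \emph{bracket} of $f_0,\dots,f_r\in\omega^a$ is
\[ [f_0,\dots,f_r]=f_0^{r+1}\,\tau\wedge\dd(f_1/f_0)\wedge\dots\wedge\dd(f_r/f_0)\in\omega^{(r+1)a+1}. \]
In a trivialization it equals $\sum_j(-1)^jf_j\,\tau\wedge\bigwedge_{i\ne j}\dd f_i$, so it is $k$-multilinear.

Consider a bigraded $\kappa$-algebra $W=\bigoplus_{a,b\ge0}W_{a,b}$, where $W_{a,b}\subset\omega^a$ is finite-dimensional and multiplication is the tensor product. Let $\Wb_{a,b}$ consist of those $h\in\omega^a$ for which some nonzero $g\in W_{a_0,b_0}$ satisfies $gh^j\in W_{a_0+ja,b_0+jb}$ for all $j\ge0$. These spaces again form a bigraded algebra. For a finite-dimensional $U\subset\Wb_{a,b}$, a single $g$ satisfies $gU^j\subset W_{a_0+ja,b_0+jb}$ for all $j$.

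\begin{dfn}[Adjoint systems]
We call $W$ an \emph{adjoint system} if the following hold.
\begin{itemize}
\item[(A1)] $\dim_\kappa W_{ja,jb}=O(j^m)$ for all $a,b$. For $b\gg0$, the space $W_{0,b}$ is birational and $W_{1,b}\ne0$.
\item[(A2)] $\Tr^e(W_{1+p^ea,\,p^eb})\subset W_{1+a,b}$.
\item[(A3)] If $a,b\ge1$ and $(N+1)a<p$, then brackets of elements of $W_{a,b}$ lie in $\Wb_{(r+1)a+1,\,(r+1)b-1}$.
\item[(A4)] For $f\in W_{0,b}$, the tensor $f\tau^{\otimes b}$ is logarithmic along every divisorial valuation of $\K/k$ that is trivial on $\kappa$.
\end{itemize}
\end{dfn}

For birational $W_{a,b}$ put $\vol(a,b)=\lim_j\dim_\kappa W_{ja,jb}/j^m$. Put $\vv=\vol(0,b)/b^m$ for $b\gg0$. The limits exist and are positive by Lemma~\ref{count} below.

\begin{thm}[Growth of adjoint systems]\label{growth}
If $p$ is sufficiently large in terms of $N$, then every adjoint system has a birational piece $W_{a,b}$ with $\vol(a,b)>b^m\vv$.
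\end{thm}

\subsection{Slices}
Let $k\subset\K_0\subset\K$ with $\K/\K_0$ a regular extension. Let $z_1,\dots,z_c$ be a separating transcendence basis of $\K_0/k$, and let $\kk$ be a separable closure of $\K_0$. Then $\kk\otimes_{\K_0}\K$ is the function field of the generic fibre, extended to $\kk$. The localization of $\kk\otimes_k\K$ at the kernel of the map to this field is regular, with parameters
\[ u_j=1\otimes z_j-z_j\otimes1. \]
We regard the first factor as scalars, so $\dd u_j=\dd z_j$.

Every nonzero element of $\kk\otimes_k\omega^a$ has a leading term $su^\beta$ with $s\in\kk\otimes_{\K_0}\omega^a$. For a $k$-subspace $U\subset\omega^a$, the \emph{slice} $U^\beta$ consists of zero and the leading coefficients of exponent $\beta$ in $\kk\otimes_kU$. It is a $\kk$-vector space, and its formation commutes with extension of scalars. We have $U^0=\kk U$ and $U^\beta U'^{\beta'}\subset(UU')^{\beta+\beta'}$.

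The next lemma is a version of the $p$-adic criterion for orders of linear systems, cf.~\cite{SV86}.

\begin{lem}\label{slices}
If $\binom\beta\gamma\ne0$ in $k$, then $U^\beta\subset U^{\beta-\gamma}$.
\end{lem}

\begin{proof}
Let the Hasse derivative $D_\gamma$ with respect to $z$ act on the first factor. It preserves $\kk\otimes_kU$, and $D_\gamma u^\beta=\pm\binom\beta\gamma u^{\beta-\gamma}$. By the Leibniz rule, it turns the leading term $su^\beta$ into the leading term $\pm\binom\beta\gamma su^{\beta-\gamma}$.
\end{proof}

\subsection{Convex bodies at the generic point}
Now take $\K_0=\K$. Let $\sO$ be the local ring of $\K\otimes_k\K$ at the diagonal, with order function $\ord$. Trivializing $\omega$, we regard $\K\otimes_kU$ as a subspace of $\sO$. Nonzero elements of $1\otimes U$ are units. Write $\nu(f)$ for the leading exponent of $f$, so $|\nu(f)|=\ord f$. Write $\nu(U)$ for the set of leading exponents in $\K\otimes_kU$.

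By Lemma~\ref{slices} and Lucas' theorem, $\nu(U)$ is stable under lowering any $p$-adic digit of any coordinate. Applied to the semigroup $\nu(\kappa)$, this gives
\[ \nu(\kappa)=\sum_{i\in I}\N\rho_i\ee_i \]
for a set of indices $I$ and powers $\rho_i$ of $p$. Put $\rho=\prod\rho_i$. For $i\in I$, choose $h_i\in\K\otimes_k\kappa$ with $\nu(h_i)=\rho_i\ee_i$.

Let $\Delta(a,b)$ be the closure of $\bigcup_j\frac1j\nu(W_{ja,jb})$. It is convex and stable under setting coordinates to zero. Hence it is stable under decreasing coordinates within the positive orthant, and it has the form $\mathbb R_{\ge0}^I\times\Delta'(a,b)$.

\begin{lem}\label{count}
We have $|I|=N-m$, and $\sO/(h_i:i\in I)$ is the local ring of $\K\otimes_\kappa\K$ at the diagonal. If $W_{a,b}$ is birational, then $\vol(a,b)=\rho\,|\Delta'(a,b)|>0$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the completion of $\K\otimes_k\kappa$ at the diagonal. It is regular of dimension $N-m$ and is a closed subring of $\widehat\sO$. Eliminating leading terms shows that $\Lambda=\K[[h_i:i\in I]]$. This proves the first sentence.

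The extension $\Frac\Lambda/\kappa$ is separable and $\K/\kappa$ is primary. So $\Lambda\otimes_\kappa\K$ is a noetherian domain, and it injects into its completion $\widehat\sO$. Thus a finite-dimensional $\kappa$-space $U$ generates a free $\Lambda$-module of rank $\dim_\kappa U$.

The set $\nu(U)$ is stable under adding $\rho_i\ee_i$ and under reducing the $i$-th coordinate modulo $\rho_i$. Eliminating leading terms again gives
\[ \dim_\kappa U=\#\{\beta\in\nu(U):\beta_i<\rho_i\text{ for }i\in I\}. \]
Let $n_j$ count the $\beta\in\nu(W_{ja,jb})$ with $\beta_i=0$ for $i\in I$. If $W_{a,b}$ is birational, then $\nu(W_{a,b})$ contains $0$ and all $\ee_i$. With $j_0=\sum\rho_i$ we obtain
\[ \rho\,n_{j-j_0}\le\dim_\kappa W_{ja,jb}\le\rho\,n_j. \]
Finally, $n_j/j^m\to|\Delta'(a,b)|$.
\end{proof}

Put $\Delta=\Delta(0,1)$ and $\Delta'=\Delta'(0,1)$. The \emph{widths} are $w_i=\sup\{t:t\ee_i\in\Delta\}$. They are positive, and finite exactly for $i\notin I$. We have
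\begin{equation}\label{box}
\Big\{y\ge0:\sum y_i/w_i<1\Big\}\subset\Delta,\qquad \vv\le\rho\prod_{i\notin I}w_i.
\end{equation}

\begin{lem}\label{lattice}
Fix $0\ne g\in W_{1,b_1}$. Let $b\ge1$ and $\beta\in\N^N$, with $\beta+\one$ in the interior of $b\Delta$. Then
\[ \beta\in\nu\big(\Tr^e(gW_{0,p^eb-b_1})\big)\subset\nu(W_{1,b})\qquad\text{for }e\gg0. \]
\end{lem}

\begin{proof}
By \eqref{semigroup}, $p^e(\beta+\one)-\one\in\nu(W_{0,p^eb-b_1})$. Extend scalars to the algebraic closure of $\K$, and apply \eqref{trace} and (A2).
\end{proof}

\section{A fibration with bounded fibres}\label{sec:fibration}

Until the end of Section~\ref{sec:growth}, suppose that Theorem~\ref{growth} fails for some $N$. For infinitely many $p$ we then have an adjoint system such that
\begin{equation}\label{V}\tag{V}
\vol(a,b)\le b^m\vv\qquad\text{whenever $W_{a,b}$ is birational.}
\end{equation}
Fix a nonprincipal ultrafilter on these primes. Limits are taken along it, and assertions are made for almost all $p$, that is, on a set belonging to it. The words ``constant'' and ``bounded'' mean independence of $p$. We may assume that $m$, $r$ and $I$ are constant.

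\begin{lem}\label{thin}
We have $\min_iw_i\le3N(N+1)$.
\end{lem}

\begin{proof}
Otherwise choose $\eta$ with $3\sum1/w_i<\eta<1/(N+1)$. Let $\beta\in\N^N$ vanish on $I$, with $\beta+2\cdot\one$ interior to $\Delta$. By Lemma~\ref{lattice}, $\nu(W_{1,1})$ contains $\beta$ and all $\beta+\ee_j$.

Write $\tau=\sum\tau_S\,\dd u_S$. The nonzero $\tau_S$ are units of $\sO$. Among the corresponding sets $S$, take the one for which $\sum_{i\in S}\ee_i$ is least. Form the bracket of elements with leading exponents $\beta$ and $\beta+\ee_j$ for $j\notin S$. Expanding in the basis $\dd u_i/u_i$ shows that its leading exponent is $(r+1)\beta$.

There are finitely many such $\beta$. By \eqref{box}, their convex hull contains $(1-\eta)\Delta'$. So (A3) gives a finite-dimensional $U\subset\Wb_{r+2,r}$ such that the convex hull of $\nu(U)$ contains $(r+1)(1-\eta)\Delta'$.

We have $gU^j\subset W_{a_0+j(r+2),\,b_0+jr}$ for all $j$. After increasing $b_0$, these pieces are birational. Now \eqref{V} gives $j(r+1)(1-\eta)\le b_0+jr$, which is false for large $j$.
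\end{proof}

Let $\lambda$ be the least positive integer with $\lambda w_i\ge4N$ for all $i$. It may depend on $p$. Call $i$ \emph{short} if $\lambda w_i$ is bounded, and \emph{long} if $\lambda w_i\to\infty$. Let $d$ and $c=N-d$ be the numbers of short and long indices. Lemma~\ref{thin} gives $d\ge1$. Lemma~\ref{lattice} gives
\begin{equation}\label{jets}
\beta\in\nu(W_{1,\lambda})\qquad\text{if }\sum\beta_i/(\lambda w_i)\le\tfrac12.
\end{equation}

\begin{lem}\label{birational}
The space $H=W_{N+1,(N+1)\lambda}$ is birational.
\end{lem}

\begin{proof}
By \eqref{jets}, there are $f_0,\dots,f_N\in W_{1,\lambda}$ such that the $f_i/f_0$ form a separating transcendence basis. They are ratios of elements of $H$. If $H$ is not birational, it therefore identifies two distinct geometric generic points $x,x'$.

The sections $f_i'=f_i-(f_i/f_0)(x)f_0$ give local parameters at both points. For large $e$, (A1) provides a linear combination $g$ of elements of $W_{N+1,(p^e+N)\lambda}$ with $g(x)\ne0=g(x')$. By (A2), $\Tr^e\big(g\,(f_1'\cdots f_N')^{p^e-1}\big)$ is a linear combination of elements of $H$. By \eqref{trace}, it vanishes at $x'$ and not at $x$. This is a contradiction.
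\end{proof}

For a prime $\fq\subset\sO$, let $\ord_\fq$ be the order function of $\sO_\fq$. Let $\deg_\fq U$ be the degree of the system induced by $U$ on the $\K$-variety with function field $\Frac(\sO/\fq)$. It equals one if $\fq$ is maximal.

\begin{lem}[B\'ezout inequality]\label{bezout}
Let $0\ne U\subset W_{a,b}$ be a $\kappa$-subspace and $\phi_1,\dots,\phi_s\in\K\otimes_kU$. Let $\fq$ be a minimal prime of height $|I|+s$ over the $h_i$, $i\in I$, and the $\phi_j$. Then
\[ \deg_\fq U\cdot\prod_{i\in I}\ord_\fq h_i\cdot\prod_j\ord_\fq\phi_j\le m!\,b^m\rho\prod_{i\notin I}w_i. \]
\end{lem}

\begin{proof}
Take a projective model of $\K/\kappa$ on which $U$ is free, and extend scalars from $\kappa$ to $\K$. By Lemma~\ref{count}, $\fq$ defines a component of the expected dimension of the intersection of the $\phi_j$. Its multiplicity is the length of $\sO_\fq/(h_i,\phi_j)$, which is at least the product of the orders. The other contributions to the intersection are nonnegative, because the system is free \cite[\S12.2]{Ful98}. So the left side is at most $\deg U$, computed over $\kappa$.

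Fix $b_1$ with $W_{0,b_1}$ birational. Then \eqref{V} gives
\[ l^m\deg U\le\deg(U^lW_{0,b_1})\le m!\,(lb+b_1)^m\vv. \]
Let $l\to\infty$ and use \eqref{box}.
\end{proof}

\begin{prp}[Bounded fibres]\label{fibration}
There are a constant $C$ and a field $\kappa\subset\K_0\subset\K$, with $\K/\K_0$ regular of transcendence degree $d$, such that:
\begin{enumerate}
\item On the generic fibre, $\deg U\le C(1+b/\lambda)^d$ for all $a,b$ and all nonzero finite-dimensional $U\subset\kk\Wb_{a,b}$.
\item For each constant $\ell$, the slices $H^\beta$ with $\beta\in\{0,\dots,\ell\}^c$ have a nonzero common element.
\end{enumerate}
\end{prp}

\begin{proof}
\emph{Step 1: A base locus of dimension $d$.}
Call $f\in\K\otimes_kW_{a,b}$ \emph{$t$-singular} if $b\ge1$ and $\ord f>tb/\lambda$. For long $i\notin I$, choose $h_i\in\K\otimes_kW_{1,\lambda}$ with $\nu(h_i)=\lfloor\lambda w_i/2\rfloor\ee_i$. The $h_i$, for all long $i$, form a regular sequence. We claim that for some constant integer $t$, one of its minimal primes $\fp$ contains all $t$-singular elements.

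Suppose this fails for $t$. Outside each minimal prime choose a $t$-singular element $f_s$. After taking powers, their bidegrees are $(a_s,b)$ with a common $b$ such that $\lambda\mid b$ and $W_{0,b}\ne0$. Let $a$ be the maximum of $b/\lambda$ and the $a_s$, and choose nonzero $g\in W_{a,b}$ and $g_0\in W_{0,b}$. The elements $f_s^ag^{a-a_s}g_0^{a_s}$ all have bidegree $(a^2,2ab)$. Write $2ab=j\lambda$. A general linear combination $f$ of these elements avoids all the minimal primes, and $\ord f>tj/2$.

By \eqref{jets}, we can complete the $h_i$ and $f$ to a system of parameters by $d-1$ elements of $\K\otimes_kW_{1,\lambda}$. Raise the parameters of bidegree $(1,\lambda)$ to the $j$-th power. Multiply these powers and $f$ by units so that all have bidegree $(a^2+j,2j\lambda)$. Lemma~\ref{bezout} at the maximal ideal gives
\[ t\le2\cdot8^m\,m!\prod_{i\text{ short}}\lambda w_i. \]
The right side is bounded, which proves the claim. Note that $\dim\sO/\fp=d$.

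\emph{Step 2: Differentiation.}
For every long $i$, choose $h_i'\in\K\otimes_kW_{1,\lambda}$ with $\nu(h_i')=(2t+1)\ee_i$. Then $\fp$ is a minimal prime of the complete intersection $(h_i')$. Hence $\sO/\fp$ has multiplicity at most $(2t+1)^c<p$.

It follows that $\Frac(\sO/\fp)$ is separable over both copies of $\K$. Indeed, each copy is a coefficient field, so extending it to an algebraic closure preserves the multiplicity. In the inseparable case, every generic length after this extension would be divisible by $p$, and so would the multiplicity.

Let $f\in\K\otimes_kW_{a,b}$ with $b\ge1$. Its Hasse derivatives in the first factor of order less than $\ord f-tb/\lambda$ are $t$-singular, so they lie in $\fp$. By separability over the second factor, these derivatives compute $\ord_\fp$. Therefore
\begin{equation}\label{diff}
\ord_\fp f\ge\ord f-tb/\lambda.
\end{equation}
Applying this to a unit times high powers of $h_i$ gives $\ord_\fp h_i\ge\rho_i$ for $i\in I$. For the other long indices it gives $\ord_\fp h_i\ge\lambda w_i/4$.

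\emph{Step 3: The fibration.}
Let $V$ be a projective model of $\K/k$, and let $Z\subset V\times V$ correspond to $\fp$. For a geometric generic point $x$, the fibre $Z_x$ of the first projection is reduced of pure dimension $d$. Its components are conjugate over $k(x)$, so they all contain $x$.

Let $y$ be a generic point of one component $Z'$. It is generic in $V$ over $k$, since $Z$ contains the diagonal. By \eqref{diff}, the sections $h_i'$ attached to $x$ have order greater than $t$ at $y$. By Step~1 applied at $y$, they vanish on $Z_y$. Their common zero set near $y$ is $Z'$, and every component of $Z_y$ passes through $y$. Thus $Z_y=Z'$. So the geometric generic fibres are irreducible, and $Z_y=Z_x$.

Let $\K_0\subset k(x)=\K$ be the field of definition of the Hilbert point of $Z_x$. It is also contained in $k(y)$, as the field of definition of $Z_y$. The point $y$ is generic on the geometrically integral $\K_0$-variety $Z_x$, whose function field is therefore $k(y)$. Hence $\K/\K_0$ is regular of transcendence degree $d$, and $\fp$ is generated by the kernel of $\K\otimes_k\K\to\K\otimes_{\K_0}\K$. Since $h_i\in\fp$ for $i\in I$, Lemma~\ref{count} gives $\kappa\subset\K_0$.

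\emph{Step 4: The estimates.}
Let $0\ne g\in W_{a,b}$ and $l=\lfloor b/\lambda\rfloor+1$. Apply Lemma~\ref{bezout} at $\fp$ to the space $W_{a,b}W_{1,\lambda}^l$ and the sections $gh_i^l$, for long $i\notin I$. This gives
\[ \deg_\fp W_{a,b}\le\deg_\fp(W_{a,b}W_{1,\lambda}^l)\le8^m\,m!\,l^d\prod_{i\text{ short}}\lambda w_i. \]
This proves (1) for $W$. For $\Wb$, apply it to $gU^j$ and let $j\to\infty$.

Assertion (2) is trivial if $c=0$. Otherwise note that $\dim H^\beta\le\dim H^0\le\deg H^0+d$ is bounded. For constant $l$, we obtain from \eqref{jets} and $\ord_\fp\le\ord$ that
\[ \binom{l+c}c\le\dim\frac{\K\otimes_kH}{\{\ord>l\}}\le\dim\frac{\K\otimes_kH}{\{\ord_\fp>l\}}=\sum_{|\beta|\le l}\dim H^\beta. \]
Only $O(l^{c-1})$ of these $\beta$ have a coordinate less than $\ell$. So for a large constant $l$, some $\beta\ge\ell\one$ with $|\beta|\le l<p$ has $H^\beta\ne0$. Now use Lemma~\ref{slices}.
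\end{proof}

\section{Lifting sections from the fibre}\label{sec:lifting}

\subsection{The limit of the fibres}
Slices now refer to the field $\K_0$ of Proposition~\ref{fibration}. The ultraproduct $\kk_\infty$ of the fields $\kk$ is algebraically closed of characteristic zero. The system $H^0$ maps the fibre birationally onto a variety of bounded degree in a projective space of bounded dimension. The equations of these varieties define a variety over $\kk_\infty$, cf.~\cite{vdDS84}. A \emph{model} is a smooth projective variety $F$ birational to it.

A model, together with finitely many divisors, sections and morphisms, specializes to $\kk$ for almost all $p$. We use the same letters for the specializations. Smoothness, geometric irreducibility, ampleness, intersection numbers and the dimension of any given cohomology group are preserved. Conversely, effective divisors of bounded degree are given by equations of bounded degree, so they come from $\kk_\infty$. The same holds for rational functions whose polar divisors have bounded degree.

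We use $\dd z=\dd z_1\wedge\dots\wedge\dd z_c$ to regard elements of $\omega^a$ as rational sections of $\omega_F^a$. This defines their order along a prime divisor $Q\subset F$. For an invertible sheaf $\sL$ of such rational sections, $\ord_Q\sL$ is the order of a local generator.

\begin{dfn}
Let $a\ge1$ be constant and $b\ge1$. We say that $(a,b)$ \emph{carries $\sL$ to order $\ell$} if $H^0(F,\sL)\subset W_{a,b}^\beta$ for all $\beta\in\{0,\dots,\ell\}^c$.
\end{dfn}

\begin{lem}\label{start}
Fix a model $F$ and a very ample divisor $A$.
\begin{enumerate}
\item For each divisor $D$ over $\kk_\infty$ there is a constant $j$ such that, for every constant $\ell$, the bidegree $(j,j\lambda)$ carries a sheaf isomorphic to $\sO_F(D)$ to order $\ell$.
\item Let $b/\lambda$ be bounded, and let $U\subset\kk\Wb_{a,b}$ be nonzero and finite-dimensional. Then the smallest invertible sheaf containing $U$ has bounded $A$-degree.
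\end{enumerate}
\end{lem}

\begin{proof}
Since $H$ is birational, some multiple of $H^0(F,D)$ by a nonzero rational section lies in a constant power of the slice $H^0$. Multiplying by the element from Proposition~\ref{fibration}(2) proves (1).

For (2), let $M$ be the free divisor defined by $U$ on a blowup of $F$. By (1) and Proposition~\ref{fibration}(1), $(M+A)^d$ is bounded. Hence so is $M\cdot A^{d-1}$.
\end{proof}

Among the sets $J$ with $\tau\wedge\dd z_J\ne0$, choose one of maximal cardinality and, subject to this, with $\sum_{j\in J}j$ maximal. Then $\tau\wedge\dd z_J=\tau_F\wedge\dd z$ for a nonzero rational form $\tau_F$ on the fibre. For a prime divisor $Q$ on a specialized model, put
\[ \eps(Q)=\inf_{b\ge1,\ 0\ne f\in W_{0,b}}\frac{\ord_Qf}b,\qquad \theta(Q)=-\eps(Q)-\ord_Q\tau_F. \]
Here $\ord_Q\tau_F$ is computed in ordinary, non-logarithmic forms. The infimum is finite by (A4). Thus $\theta(Q)$ measures the poles of the tensors $f\tau_F^{\otimes b}$.

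\subsection{Creating and lifting poles}

\begin{lem}[Creating poles]\label{gain}
Suppose that $(a,b)$ carries a very ample sheaf $\sL$ to order one. Then $W_{a,b}$ has a nonzero bracket.

Let $Q$ be a prime divisor over $\kk$ and $x=\ord_Q\sL$. Assume that all elements of $W_{a,b}$ have order at least $x$ along $Q$. Put $(\tilde a,\tilde b,\tilde x)=(N+1)(a,b,x)$. Then:
\begin{enumerate}
\item $\Wb_{\tilde a+1,\tilde b-1}$ has an element of order at most $\tilde x+\ord_Q\tau_F$.
\item For $0\ne h\in\Wb_{a',b'}$ and $b_0\ge1$, the space $W_{\tilde a+a'+1,\,\tilde b+b'+b_0}$ has an element of order at most $\tilde x+\ord_Qh+\lfloor b_0\eps(Q)\rfloor$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $f_0\in W_{a,b}$ of order $x$. We claim that the forms $\dd(f/f_0)$, $f\in W_{a,b}$, generate $\Omega_{\sO_{F,Q}/k}$. Since $F$ is smooth, the $\dd z_j$ span a direct summand of this module.

Take an element with leading term $su_j$, where $s$ generates $\sL$ at $Q$. It shows that the span of our forms contains a form
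\[ (s/f_0)\,\dd z_j+\sum_{l>j}c_l\,\dd z_l. \]
This form is regular, so the $c_l$ are regular. Hence the span contains all $\dd z_j$. Modulo these, it is everything because $\sL$ is very ample. This proves the claim. The same argument at the generic point needs no assumption on orders, and gives a nonzero bracket.

Choose $f_1,\dots,f_N\in W_{a,b}$ so that the $\dd(f_j/f_0)$ form a basis. The order of $\tau$ is at most that of $\tau_F$. So the bracket of $f_0$ with some $r$ of the $f_j$ has order at most $(r+1)x+\ord_Q\tau_F$. Multiplying by $f_0^{N-r}$ proves (1).

For (2), choose $f\in W_{0,b_1}$ with $\lfloor b_0\ord_Q(f)/b_1\rfloor=\lfloor b_0\eps(Q)\rfloor$. Put
\[ \xi=\tilde x+\ord_Qh+b_0\ord_Q(f)/b_1. \]
Let $g$ be as in the definition of $\Wb$ for $h$, and fix a large $j$. For $e\gg0$ consider
\[ \Phi=g\,h^{p^e}g'f^l\,\Psi(f_0,\dots,f_N), \]
where $\Psi$ is homogeneous of degree $(N+1)p^e-j$ over $k$. By (A1), we can choose $g'$ from a fixed finite set of nonzero homogeneous elements of $W$, and $l=p^eb_0/b_1+O(1)$, so that $\Phi$ has bidegree
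\[ \big(1+p^e(\tilde a+a'),\ p^e(\tilde b+b'+b_0)\big). \]

The valuation $\ord_Q$ is unramified over its restriction to $\K$. Realize this restriction as a divisor $\{y_1=0\}$ on a smooth $k$-variety, with coordinates $y_1,\dots,y_N$ at a general closed point of the divisor. There each of $f_0,g,h,g',f$ is a unit times a power of $y_1$. Linear combinations of $1$ and the $f_i/f_0$ have every leading exponent $\ee_i$. So $\Psi(1,f_1/f_0,\dots,f_N/f_0)$ can be given any leading exponent $\gamma\in\N^N$ with $|\gamma|\le\deg\Psi$.

We want $\Phi$ to have leading exponent $p^e(\lfloor\xi\rfloor\ee_1+\one)-\one$. This requires $\gamma_1=p^e(\lfloor\xi\rfloor+1-\xi)+O(1)$ and $\gamma_i=p^e-1$ for $i>1$, which is possible for large $e$. By \eqref{trace}, $\Tr^e\Phi$ then has order at most $\lfloor\xi\rfloor$ along $Q$.
\end{proof}

\begin{lem}[Lifting adjoint sections]\label{lift}
On a model $F$, fix a very ample divisor $A$, a divisor $D$ and a smooth reduced divisor $B$, possibly zero. For every sufficiently large constant $n'$, the following holds.

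Suppose that $(a,b)$ carries $\sL\cong\sO_F(D+n'A)$ to order $\ell+2$. Suppose also that
\begin{equation}\label{strict}
\parbox{0.8\textwidth}{for each component $Q$ of $B$, some $\Wb_{la,lb}$ with $l\ge1$ has an element of order less than $l\ord_Q\sL$ along $Q$.}
\end{equation}
Then $(a+1,b)$ carries $\omega_F\otimes\sL(B)$ to order $\ell$.
\end{lem}

\begin{proof}
Choose $n_1$ with $D+(n_1-d)A$ ample, and put $\sN=\omega_F(B+D+n_1A)$. Take $n'$ so large that $D+n'A$ is very ample and \eqref{koszul} applies with $\sM=\sO_F((n'-n_1)A)$. From now on $p$ is fixed.

By Lemma~\ref{gain} and (A3), the closed cone spanned by the bidegrees occurring in $W$ contains $((r+1)a+1,(r+1)b-1)$. It also contains $(0,1)$, so $(a,b)$ is an interior point. By \eqref{semigroup}, any nonzero homogeneous element of $W$ has a nonzero multiple whose bidegree has the form $(1+ja,jb)$.

Combine this with high powers of the elements in \eqref{strict}, equalize degrees by general sections of $\sL$, and take a general linear combination. We obtain $0\ne g\in W^0_{1+ja,jb}$ which, as a rational section of $\omega_F\otimes\sL^j$, has a pole along every component of $B$. Let $T$ be its divisor of zeros.

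Extend scalars to the algebraic closure of $\kk$. For large $e$, the space $H^0(\sL^{p^e-j})$ is spanned by products of sections of $\sL$. Given $\beta\in\{0,\dots,\ell\}^c$, write $p^e(\beta+\one)-\one$ as a sum of $p^e-j$ elements of $\{0,\dots,\ell+2\}^c$. The slice of $W_{1+p^ea,p^eb}$ with this exponent then contains
\[ gH^0(\sL^{p^e-j})\supset H^0\big(\omega_F\otimes\sL^{p^e}(B-T)\big). \]
By \eqref{trace} and (A2), $W^\beta_{a+1,b}$ contains the image of the last space under the trace of $F$. We show that this image is $H^0(\omega_F\otimes\sL(B))$.

For large $e$, the map $\mathrm{Fr}^e_*\,\omega_F(B-T)\to\omega_F(B)$ is surjective. Outside $B$ this follows from \eqref{trace}. Along $B$ it follows by taking residues, since $B$ is smooth and has no component in $T$.

We now argue as in \cite{Kee08}. By Serre vanishing, $\mathrm{Fr}^e_*\,\omega_F(B-T+p^e(D+n_1A))$ is $0$-regular with respect to $A$, hence globally generated. The traces of its sections therefore form a space $S$ generating $\sN$. Our image contains $S\cdot H^0(\sM)$, and we conclude by \eqref{koszul}.
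\end{proof}

\subsection{Boundedness of the form and its poles}

\begin{prp}\label{bounded}
Up to multiplication by rational functions, the forms $\tau_F$ are the specializations of one rational form $\tau_\infty$. On any model, the prime divisors $Q$ over $\kk$ with $\theta(Q)>0$ have bounded total degree.
\end{prp}

\begin{proof}
By Lemma~\ref{start}, some $(a,b)=(j,j\lambda)$ carries a large constant power $\sL$ of a very ample sheaf to order two. Choose sections $s,s_1,\dots,s_d$ such that the $y_i=s_i/s$ come from a transcendence basis over $\kk_\infty$.

Let $S\subset\{1,\dots,d\}$ have $r-|J|$ elements. Take the bracket of elements with leading terms $s$, $s_i$ for $i\in S$, and $su_l$ for $l\in J$. By the choice of $J$, its restriction to $F$ is $\pm s^{r+1}\tau_F\wedge\dd y_S$. By (A3) and Lemma~\ref{start}(2), the ratios of the coefficients of $\tau_F$ have polar divisors of bounded degree. This proves the first assertion.

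For the second, put $U=W_{(2N+2)a+2,\,(2N+2)b}$. By Lemma~\ref{lift} with $B=0$, the space $\kk W_{a+1,b}$ contains the sections of the globally generated sheaf $\omega_F\otimes\sL$. Since $U\supset W_{a+1,b}^2W_{a,b}^{2N}$, the smallest invertible sheaf containing $U$ contains $\omega_F^2\otimes\sL^{2N+2}$.

Let $\theta(Q)>0$ and $x=\ord_Q\sL$. We claim that $U$ has an element of order less than $(2N+2)x$. This is clear if $W_{a,b}$ has an element of order less than $x$. Otherwise apply Lemma~\ref{gain}(2), with $b_0=1$, to the element $h$ from Lemma~\ref{gain}(1). The resulting element of $U$ has order at most
\[ (2N+2)x+\ord_Q\tau_F+\lfloor\eps(Q)\rfloor=(2N+2)x-\lceil\theta(Q)\rceil. \]
This proves the claim, and Lemma~\ref{start}(2) bounds the total degree of these $Q$.
\end{proof}

On a model $F$, let $L_F$ be the divisor of $\tau_\infty$. Let $Q=\{y=0\}$ be a prime divisor over $\kk_\infty$, and let $\tau_0$ be a multiple of $\tau_\infty$ of order zero along $Q$. Call $Q$ \emph{residual} if $\tau_0/y$ is a logarithmic form.

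The specialization of $Q$ is generically smooth over $\kk$. So the $\dd z_j$ are part of a basis of logarithmic forms along it. By (A4), the tensors $f\tau_F^{\otimes b}$ are therefore logarithmic along $Q$. This gives
\begin{equation}\label{residual}
\theta(Q)\le1,\qquad\text{and}\qquad\theta(Q)\le0\ \text{ unless $Q$ is residual.}
\end{equation}
By the definition of $\theta$, the system $W^0_{0,b}$ embeds into the sections of the $b$-th multiple of
\begin{equation}\label{big}
L_F+\sum_Q\max\{\theta(Q),0\}\,Q.
\end{equation}
In particular, this divisor is big in characteristic $p$.

\section{Proof of Theorem~\ref{growth}}\label{sec:growth}

\subsection{Input from characteristic zero}

\begin{prp}\label{zero}
Let $(F,\Theta)$ be an snc pair on a model. Assume that the components of $\Theta$ are residual and that the coefficients have the form $1-1/l$ with $l\in\N\cup\{\infty\}$. Suppose that $L_F+\Theta$ has positive degree on every covering family of curves. Then for every big divisor $A$,
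\[ \lim_{\eta\to0^+}\eta^{-d}\vol(K_F+\Theta+\eta A)=\infty. \]
\end{prp}

\begin{proof}
If $Q=\{y=0\}$ has coefficient $1-1/l$ with $l$ finite, then $y^{1/l}\tau_0/y$ is regular on the cover extracting $y^{1/l}$. Thus, on an adapted cover, $L_F+\Theta$ maps nontrivially to an exterior power of the orbifold cotangent bundle of $(F,\Theta)$.

Suppose first that $K_F+\Theta$ is not pseudoeffective. By \cite[Cor.~1.3.3]{BCHM10}, an MMP with ample scaling ends with a dlt Mori fibre space. Let $(T,\Theta_T)$ be a general fibre. General complete intersection curves in the fibres avoid the locus modified by the MMP. So the transform of $L_F+\Theta$ is positive on them, and hence ample on $T$.

Pass from $\tau_\infty$ to a $q$-form on $T$ in the same way as we passed from $\tau$ to $\tau_F$. By the first paragraph, this form spans a rank one subsheaf of $\Omega_T^{[q]}(\log\lfloor\Theta_T\rfloor)$ of orbifold Kodaira dimension $\dim T$. On a projective log canonical pair with standard coefficients, such a subsheaf has orbifold Kodaira dimension at most $q$ \cite[Thm.~1.2]{Gra15}. Hence $q=\dim T$ and $K_T+\Theta_T$ is big. This is impossible on a Mori fibre.

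So $K_F+\Theta$ is pseudoeffective. Suppose that the positive part $P_\sigma$ of its divisorial Zariski decomposition \cite{Nak04} is numerically trivial, that is, its numerical dimension is zero. By \cite{Gon11}, the pair has a minimal model, on which the log canonical divisor is numerically trivial. General complete intersection curves on that model give a covering family $\Gamma$ on $F$ with $(K_F+\Theta)\cdot\Gamma=0$.

Since $K_F+\Theta$ is pseudoeffective, all quotients of tensor powers of the orbifold cotangent bundle have nonnegative degree on $\Gamma$ \cite[Thm.~1.3]{CP19}. The tensor powers themselves have degree zero. Hence $(L_F+\Theta)\cdot\Gamma\le0$, a contradiction.

Thus $P_\sigma\not\equiv0$. We may assume that $A$ is ample. Adding $\eta A$ to the moving parts of $K_F+\Theta+\eta A$ gives
\[ \vol(K_F+\Theta+2\eta A)\ge\eta^{d-1}\,P_\sigma\cdot A^{d-1}, \]
and $P_\sigma\cdot A^{d-1}>0$.
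\end{proof}

\subsection{Choosing a boundary}
Apply Proposition~\ref{bounded} on one model and take a log resolution. We obtain a model $F_1$ and a reduced snc divisor $\Sigma$ containing every $Q\subset F_1$ with $\theta(Q)>0$. Fix a very ample $A$ on $F_1$ with $A-\Sigma$ ample.

A \emph{toroidal model} is obtained from $(F_1,\Sigma)$ by successively blowing up strata. A \emph{toroidal divisor} is a component of the preimage of $\Sigma$ on such a model. We keep the notation $A$, $\Sigma$ for the pullbacks.

Call a number $\vartheta\in(0,1)$ \emph{admissible} for $Q$ if one of the following holds:
\begin{itemize}
\item $\vartheta\le\theta(Q)$. In this case put $b_Q=-1$.
\item $\lambda\to\infty$, and $\vartheta\le b_Q\eps(Q)-\lfloor b_Q\eps(Q)\rfloor$ for a constant integer $b_Q\ge1$.
\end{itemize}

\begin{prp}\label{boundary}
For every $M>0$ there are a toroidal model $F$, a rational number $\eta>0$ and a $\Q$-divisor $\Theta'=\sum\vartheta_QQ$ with smooth support and admissible coefficients such that
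\[ \vol(K_F+\Theta'+\eta A)>M\eta^d. \]
\end{prp}

\begin{proof}
We first assign to each toroidal divisor a number $\Theta(Q)\in[0,1]$ such that all smaller positive numbers are admissible. Let $\Theta_F$ be the resulting divisor on $F$. We will arrange that for every $M'$ there is a rational $\eta>0$ with
\begin{equation}\label{uniform}
\vol(K_F+\Theta_F+\eta A)>M'\eta^d\qquad\text{on all toroidal models }F.
\end{equation}
Put $\theta_\infty(Q)=\lim\theta(Q)$.

\emph{Case 1: $\lambda$ is bounded.}
Set $\Theta(Q)=\max\{\theta_\infty(Q),0\}$. For each $p$, choose $b$ such that $\nu(W_{0,b})$ contains a point beyond $b/\lambda$ on every coordinate axis. Let $M_b$ be the free divisor defined by $W^0_{0,b}$ on a blowup of the fibre. The corresponding sections have an isolated common zero of order at least $b/\lambda$ at the diagonal point. Hence $M_b^d\ge(b/\lambda)^d$.

On the other hand, $(M_b/b+A)^d$ is bounded, by Lemma~\ref{start}(1) and Proposition~\ref{fibration}(1). For nef divisors $D_1,D_2$, the difference $D_1-D_2$ is big if $D_1^d>d\,D_1^{d-1}\cdot D_2$. This is \cite[Thm.~2.2.15]{Laz04}, whose proof works in any characteristic. So $M_b/b-\delta A$ is big for a constant $\delta>0$.

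The divisor \eqref{big} minus $\delta A$ is therefore big on every toroidal model, with the same $\delta$. Covering families of curves specialize. In the limit, $L_F+\Theta_F-\delta A$ is nonnegative on all of them, hence pseudoeffective \cite{BDPP13}.

By \eqref{residual}, the big divisor $L_F+\lceil\Theta_F\rceil$ defines a subsheaf of logarithmic forms. Bogomolov--Sommese vanishing shows that $\tau_\infty$ has top degree, so $L_F=K_F$. Thus $\vol(K_F+\Theta_F)\ge\delta^dA^d$, which gives \eqref{uniform}.

\emph{Case 2: $\lambda\to\infty$.}
Set
\[ \Theta(Q)=\begin{cases}
0&\text{if }\theta(Q)\le0,\\
1-1/l&\text{if $0<\theta(Q)\le\theta_\infty(Q)<1$ and $\theta_\infty(Q)\in\Q$ has denominator $l$,}\\
1&\text{otherwise.}
\end{cases} \]
Then $\theta(Q)\le\Theta(Q)$. To check admissibility, recall that $\eps(Q)\equiv-\theta(Q)$ modulo $\Z$. In the middle case, choose $b_Q$ with $-b_Q\theta_\infty\equiv1-1/l$. The last case has three subcases.
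\begin{itemize}
\item If $\theta_\infty=1$, use $b_Q=-1$.
\item If $\theta_\infty$ is irrational, its multiples are dense modulo $\Z$.
\item If $\theta_\infty$ is rational and $\theta>\theta_\infty$, take for $b_Q$ its denominator. The fractional part of $b_Q\eps(Q)$ then tends to one.
\end{itemize}

For sufficiently divisible $s$, the sections of $s(K_F+\Theta_F+\eta A)$ are the sections of $s(K_{F_1}+\Sigma+\eta A)$ vanishing to order at least $s(1-\Theta(Q))$ along each toroidal $Q\subset F$. The toroidal divisors with a given centre on $F_1$ are monomial valuations, with weight vectors $\alpha$ of positive integers. For those with $\Theta(Q)<1$, write $1-\Theta(Q)=1/l$. If $(\alpha,l)\le(\alpha',l')$ coordinatewise, the first vanishing condition implies the second.

By Dickson's lemma, finitely many conditions imply all the others, independently of $s$ and $\eta$. So there is one toroidal model $F_2$ on which the volume in \eqref{uniform} is least, for every $\eta$.

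Since \eqref{big} is big and $\theta\le\Theta$, the divisor $L_{F_2}+\Theta_{F_2}$ is big after specialization. It is therefore positive on every covering family of curves over $\kk_\infty$. Now \eqref{residual} and Proposition~\ref{zero} give \eqref{uniform}.

\emph{Conclusion in both cases.}
Take $M'=2^dM$. Only finitely many toroidal divisors satisfy $\Theta(Q)>\eta\ord_Q\Sigma$. Choose a toroidal model $F$ on which they all appear and are pairwise disjoint. Give each of them a rational coefficient between $\Theta(Q)-\eta\ord_Q\Sigma$ and $\Theta(Q)$, strictly less than the latter. The resulting divisor satisfies $\Theta'\ge\Theta_F-\eta\Sigma$. Hence
\[ \vol(K_F+\Theta'+2\eta A)>M(2\eta)^d. \qedhere \]
\end{proof}

\subsection{The iteration}
By Lemma~\ref{start}, there are a constant $j_1$ and a sheaf $\sM\cong\sO_{F_1}(A)$ with $H^0(\sM)\subset W^0_{j_1,j_1\lambda}$. Fix $M>Cj_1^d$, with $C$ as in Proposition~\ref{fibration}. Take $F$, $\eta$ and $\Theta'$ from Proposition~\ref{boundary}.

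By Fujita approximation \cite[\S11.4]{Laz04}, we can choose $s$ such that $s\eta$ and $s\Theta'$ are integral and
\[ \sS=\omega_F^s\otimes\sM^{s\eta}(s\Theta')\qquad\text{satisfies}\qquad\deg H^0(\sS)>M(s\eta)^d. \]
Write $s\Theta'=B_1+\dots+B_s$ with each $B_i$ reduced, hence smooth. Choose an integer $a_*\ge0$ with $a_*\vartheta_Q\ge s+2$ for all components $Q$ of $\Theta'$.

By Lemma~\ref{start}, some $(j_0,j_0\lambda)$ carries a high constant power $\sL_0$ of a very ample sheaf to order $\ell$. Here $\ell$ is any constant, and $j_0$ does not depend on it. We take the power so high that $\sL_0\otimes\omega_F^{a_*}$ is very ample and that Lemma~\ref{lift} and \eqref{koszul} apply below. This is possible because only finitely many twists of $\sL_0$ occur, up to isomorphism.

The trace sends a form of order $o$ to one of order at least $\lfloor o/p^e\rfloor$. So Lemma~\ref{lattice}, with $\beta=0$ and $e$ large, gives $0\ne g\in W_{1,\lambda}$ such that
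\[ \ord_Qg\ge\lambda\eps(Q)-2\qquad\text{for all components $Q$ of $\Theta'$.} \]

\begin{clm}
Let $j\ge0$ be constant, let $0\le i\le s$, and let $g_1,\dots,g_j\in H^0(\sS)$ be nonzero. Put
\[ a_0=j_0+js\eta j_1,\qquad a'=1+a_*+js+i,\qquad (a,b)=(a_0+a',\,(a_0+1)\lambda). \]
If $\ell\ge2a'$, then $(a,b)$ carries
\[ \sL=g\,g_1\cdots g_j\cdot\sL_0\otimes\omega_F^{a_*+i}(B_1+\dots+B_i) \]
to order $\ell-2a'$.
\end{clm}

\begin{proof}
For $i=j=0$, multiply $\sL_0$ by $g$ and apply Lemma~\ref{lift} with $B=0$ a total of $a_*$ times.

To pass from $(j,s)$ to $(j+1,0)$, multiply by $H^0(\sM)^{s\eta}$ and use \eqref{koszul}. The resulting sheaf is $gg_1\cdots g_j\cdot\sL_0\otimes\omega_F^{a_*}\otimes\sS$, and it contains the required one.

To pass from $(j,i)$ to $(j,i+1)$, we apply Lemma~\ref{lift} with $B=B_{i+1}$. We must check \eqref{strict} at a component $Q$ of $\Theta'$. Put $x=\ord_Q\sL$ and $x_0=\ord_Q(\sL_0\otimes\sM^{js\eta})$. Then
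\begin{equation}\label{slack}
x\ge x_0+\lambda\eps(Q)-2-js\vartheta_Q-i>x_0+\lambda\eps(Q)-a'\vartheta_Q.
\end{equation}
If $W_{a,b}$ has an element of order less than $x$, we are done. Otherwise use Lemma~\ref{gain}: part (1) if $b_Q=-1$, and part (2) with $h=1$ if $b_Q\ge1$. By admissibility, we get
\[ h\in\Wb_{(N+1)a+1,\,(N+1)b+b_Q},\qquad\ord_Qh\le(N+1)x+b_Q\eps(Q)-\vartheta_Q. \]
In either case $\lambda-a'b_Q\ge0$.

Choose $f_0\in W_{a_0,a_0\lambda}$ of order at most $x_0$. Choose $f\in W_{0,b_1}$ with $\ord_Q(f)/b_1$ close to $\eps(Q)$. The element
\[ (f_0h^{a'})^{b_1}f^{\lambda-a'b_Q} \]
has bidegree $l(a,b)$, where $l=b_1((N+1)a'+1)$. By \eqref{slack}, its order is less than $lx$. This proves \eqref{strict}.
\end{proof}

For each constant $j$, take $\ell$ large and $i=0$. The claim shows that $W^0_{a,b}$ contains a nonzero multiple of $H^0(\sS)^j$. By Proposition~\ref{fibration}(1),
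\[ M(js\eta)^d\le C\,(2+j_0+js\eta j_1)^d. \]
For large $j$ this contradicts $M>Cj_1^d$. Theorem~\ref{growth} is proved.\qed

\section{Proof of Theorem~\ref{main}}\label{sec:main}

Choose $p_0(n)$ so that Theorem~\ref{growth} holds for all $N\le n$ and $p>p_0(n)$. Let $\pi\colon Y\to X$ be a log resolution, with $E$ as in the introduction. We may assume that $X$ is affine. Let $\sigma$ be a section of $\Omega_X^{[q]}(\log\lfloor D\rfloor)$, and let $G=\sum g_PP$ be its pole divisor as a rational section of $\Omega_Y^q(\log E)$. Then $G$ is exceptional. Suppose that $G\ne0$.

Let $R$ be the local ring of $X$ at a generic point of $\pi(G)$, with residue field $\kappa$. Replace $Y$ by its base change to $R$. After an \'etale base change, $\kappa$ is separably closed in $k(P)$ for every component $P$ of $G$. Put $m=\dim R-1\ge1$ and
\[ M_{a,b}=H^0\big(Y,a(K_Y+E)-bG\big),\qquad\fa_b=M_{0,b}\subset R. \]

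\subsection*{Step 1: Essential components}
For $0\ne f\in R$, let $S(f)$ be the set of components $P$ of $G$ at which $\ord_P(f)/g_P$ is least. Call $P$ \emph{essential} if $S(f_P)=\{P\}$ for some $f_P$.

If $S(f)$ contains two components, choose $u\in R$ on which their normalized valuations differ. Then $S(uf^j)\subsetneq S(f)$ for large $j$. So every $S(f)$ contains an essential component, and membership in $\fa_b$ can be tested on the essential components.

Let $P$ be essential. We may assume that $\ord_Pf_P$ is a positive multiple of $g_P$. The values of $\ord_P$ on $R$ meet every residue class modulo $\ord_Pf_P$. Multiplying by powers of $f_P$, we find for all $b\gg0$ and $0\le i\le g_P$ an element $u\in R$ with
\begin{equation}\label{peak}
\ord_Pu=bg_P+i,\qquad\ord_{P'}u\ge(b+1)g_{P'}\quad\text{for }P'\ne P.
\end{equation}

\subsection*{Step 2: The adjoint system on an essential component}
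Let $P$ be essential, with local equation $t$. Put $g=g_P$, $\K=k(P)$ and $N=n-1$. By adjunction, we may define
\[ W_{a,b}=(t^{-bg}M_{a,b})\big|_P\subset\omega^a. \]
Write $(t^g\sigma)|_P=\sigma_0+\frac{\dd t}t\wedge\sigma_1$ with rational forms $\sigma_0,\sigma_1$ on $P$. If $\sigma_1=0$ and $p\nmid g$, replace $\sigma$ by $\dd\sigma$ for this component, keeping $G$. This is a section of $\Omega_Y^{q+1}(\log E)(G)$, and the residue of $t^g\dd\sigma$ is $-g\sigma_0\ne0$. So we are in one of two cases:
\begin{itemize}
\item[(a)] $\sigma_1\ne0$. Then put $\tau=\sigma_1$.
\item[(b)] $\sigma_1=0$ and $p\mid g$. Then put $\tau=\sigma_0$.
\end{itemize}

\begin{clm}
$W$ is an adjoint system.
\end{clm}

\begin{proof}
The growth bound in (A1) holds because $P$ is proper over $\kappa$ of dimension $m$. By \eqref{peak}, $W_{0,b}\ne0$ for $b\gg0$. Given finitely many rational sections of $a(K_Y+E)$ of order zero along $P$, multiply them by the $g$-th power of a common denominator and by a high power of $f_P$. They then lie in one $M_{a,b}$ and have nonzero images in $W_{a,b}$. For $a=0,1$ this proves the rest of (A1).

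Property (A2) holds because the Cartier operator preserves $\omega_Y(E)$ and commutes with residues.

By the residue sequence, $f\tau^{\otimes b}$ is a regular logarithmic tensor on the snc pair $(P,(E-P)|_P)$ for $f\in W_{0,b}$. A valuation trivial on $\kappa$ has a centre on $P$, and logarithmic forms pull back to logarithmic forms. This proves (A4).

For (A3), let $f_0,\dots,f_r\in M_{a,b}$, and let $\phi$ be the bracket of their images. Put $(a',b')=((r+1)a+1,(r+1)b-1)$ and
\[ \xi=f_0^{r+1}\,\sigma\wedge\dd(f_1/f_0)\wedge\dots\wedge\dd(f_r/f_0). \]
In case (a), $\xi\in M_{a',b'}$ and its image is $\pm\phi$.

In case (b), $\xi$ is a twisted logarithmic $(n-1)$-form. Equivalently, it is a section of $T_Y(-\log E)\otimes\sO_Y(a'(K_Y+E)-b'G)$. We let it act by a classical invariant operator, cf.~\cite{Gro80}. For a local generator $\Omega$ of $\omega_Y(E)$, write $\xi=\xi_0\Omega^{a'}$ and set
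\[ \xi*(h\,\Omega^{l})=\big((1-a')\,\xi_0(h)+l\,h\operatorname{div}_\Omega\xi_0\big)\,\Omega^{l+a'}. \]
Here $\operatorname{div}_\Omega$ is the divergence. The result is independent of $\Omega$, because
\[ \operatorname{div}_{u\Omega}(u^{-a'}\xi_0)=u^{-a'}\big(\operatorname{div}_\Omega\xi_0+(1-a')\,\xi_0(u)/u\big). \]
As $\xi$ is logarithmic, the operator maps $M_{l,l'}$ to $M_{l+a',l'+b'}$.

At the generic point of $P$, take $\Omega=\frac{\dd t}t\wedge\dd x_1\wedge\dots\wedge\dd x_N$. The leading term of $\xi_0$ is $\pm t^{b'g}\phi\,t\partial_t$. Since $p\mid g$, the divergence of $\xi_0$ has order greater than $b'g$. Also $p\nmid1-a'$, by the hypothesis in (A3). So if $p\nmid\ord_Ph$, the operator multiplies the leading term of $h$ by $t^{b'g}\phi$ and a nonzero constant. The new order is again prime to $p$.

Start with $h_0\in R$ of order prime to $p$, and put $h_{j+1}=\xi*h_j$. For a large $l$, independent of $j$, the sections $h_0^{g-1}f_P^lh_j$ lie in $M_{ja',\,b_0+jb'}$, where $b_0g=\ord_P(h_0^gf_P^l)$. Up to nonzero constants, their images are one fixed nonzero element of $W_{0,b_0}$ times $\phi^j$. Thus $\phi\in\Wb_{a',b'}$.
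\end{proof}

\subsection*{Step 3: Counting lengths}
Write $W^P$, $\vol_P$ and $\vv_P$ for the objects attached to $P$. Sums over $P$ run over the essential components. For a fixed large $b_1$ and all $b\ge b_1$, we have
\begin{align}
\operatorname{length}(\fa_b/\fa_{b+1})&\le\sum_Pg_P\dim_\kappa W^P_{0,b+b_1+1},\label{upper}\\
\operatorname{length}(M_{a,b}/M_{a,b+1})&\ge\sum_Pg_P\dim_\kappa W^P_{a,b-b_1}.\label{lower}
\end{align}
To see this, filter by the order along each $P$, which gives $g_P$ graded pieces. For \eqref{upper}, the essential components detect $\fa_{b+1}$, and multiplication by an element from \eqref{peak} embeds each piece into $W^P_{0,b+b_1+1}$. For \eqref{lower}, multiply lifts of a basis of $W^P_{a,b-b_1}$ by the elements from \eqref{peak} with $0\le i<g_P$. The products are independent in the pieces at $P$ and vanish in the pieces at all other components.

Put $V=\sum_Pg_P\vv_P>0$. Summing \eqref{upper} gives
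\begin{equation}\label{colength}
\operatorname{length}(R/\fa_b)\le\frac V{m+1}\,b^{m+1}+o(b^{m+1}).
\end{equation}

Apply Theorem~\ref{growth} to each $W^P$. By Lemma~\ref{count} and the Brunn--Minkowski inequality, $\vol_P^{1/m}$ is homogeneous and superadditive. So there are $a\ge1$ and $b_0$ such that $a(K_X+D)$ is trivial over $R$ and
\[ \vol_P(a,b)\ge(b+2)^m\vv_P\qquad\text{for all essential $P$ and all }b\ge b_0. \]
Fix an integer $s>b_0$. We have $\dim W^P_{ja,b'}\ge\dim W^P_{ja,jb}$ for $b'\ge jb+b_1$. Summing \eqref{lower} therefore gives
\begin{align*}
\liminf_{j\to\infty}\frac{\operatorname{length}(M_{ja,0}/M_{ja,js})}{j^{m+1}}
&\ge V\sum_{b=b_0}^{s-1}(b+2)^m\\
&\ge\frac V{m+1}\big((s+1)^{m+1}-(b_0+1)^{m+1}\big).
\end{align*}

We now use log canonicity. Let $\alpha$ generate $a(K_X+D)$ over $R$. Then $M_{ja,0}\subset R\alpha^j$. The order of $\alpha$ along an exceptional divisor, as a rational section of $a(K_Y+E)$, is $a$ times the log discrepancy. It is therefore nonnegative. Hence
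\[ M_{ja,0}\cap\fa_b\alpha^j\subset M_{ja,b}, \]
and $M_{ja,0}/M_{ja,js}$ is a subquotient of $R/\fa_{js}$. Comparing with \eqref{colength}, we obtain
\[ (s+1)^{m+1}-(b_0+1)^{m+1}\le s^{m+1}. \]
Since $m\ge1$, this is false for large $s$. Thus $G=0$, and Theorem~\ref{main} is proved.\qed

\subsection*{Proof of Corollary~\ref{codim}}
At a point of codimension at most three, the localized pair has a log resolution. This follows from resolution of three-dimensional excellent schemes \cite{CoP19} and embedded resolution of two-dimensional ones \cite{CJS20}. The resolution spreads out to a neighbourhood of the point, and Theorem~\ref{main} applies there.\qed

\subsection*{Proof of Theorem~\ref{global}}
Take $\kappa=k$, $\K=k(X)$ and $W_{a,b}=H^0(X,a(K_X+D)+bL)$. Let $\tau$ be the image of the rational section $1$ of $\sO_X(L)$. Bigness gives (A1), and the Cartier operator gives (A2). The inclusion $\sO_X(L)\subset\Omega^q_X(\log D)$ gives (A3) and (A4). Theorem~\ref{growth} and superadditivity now give the volume inequality. If $-(K_X+D)$ were pseudoeffective, we would have $\vol(K_X+D+sL)\le\vol(sL)$ for all $s>0$.\qed

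\begin{thebibliography}{BCHM10}

\bibitem[AI20]{AI20} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[CP19]{CP19} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[CJS20]{CJS20} V.~Cossart, U.~Jannsen and S.~Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

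\bibitem[CoP19]{CoP19} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem[vdDS84]{vdDS84} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[FL25]{FL25} M.~Fulger and V.~Lozovanu, \emph{Infinitesimal successive minima, partial jets and convex geometry}, arXiv:2503.11042.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Gon11]{Gon11} Y.~Gongyo, \emph{On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[Gra15]{Gra15} P.~Graf, \emph{Bogomolov--Sommese vanishing on log canonical pairs}, J. Reine Angew. Math. \textbf{702} (2015).

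\bibitem[Gra21]{Gra21} P.~Graf, \emph{Differential forms on log canonical spaces in positive characteristic}, J. London Math. Soc. \textbf{104} (2021); arXiv:1905.01968.

\bibitem[GKKP11]{GKKP11} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011).

\bibitem[Gro80]{Gro80} P.~Grozman, \emph{Classification of bilinear invariant operators on tensor fields}, Funct. Anal. Appl. \textbf{14} (1980).

\bibitem[HM10]{HM10} C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type II}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[HMX13]{HMX13} C.~Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013).

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

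\bibitem[JS26]{JS26} \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[KK12]{KK12} K.~Kaveh and A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

\bibitem[Kaw21]{Kaw21} T.~Kawakami, \emph{Bogomolov--Sommese vanishing and liftability for surface pairs in positive characteristic}, arXiv:2108.03768.

\bibitem[Kaw22]{Kaw22} T.~Kawakami, \emph{Extendability of differential forms via Cartier operators}, arXiv:2207.13967.

\bibitem[Kaw26a]{Kaw26a} T.~Kawakami, \emph{Local vanishing for $F$-pure threefolds}, arXiv:2604.14760.

\bibitem[Kaw26b]{Kaw26b} T.~Kawakami, \emph{Differential forms on $F$-singularities}, arXiv:2612.29849.

\bibitem[KS25]{KS25} T.~Kawakami and K.~Sato, \emph{Extending one-forms on $F$-regular singularities}, arXiv:2502.17148.

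\bibitem[KW26]{KW26} T.~Kawakami and J.~Witaszek, \emph{Higher $F$-rational singularities}, arXiv:2604.12362.

\bibitem[Kee08]{Kee08} D.~Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008).

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[MS14]{MS14} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem[Nak04]{Nak04} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Pau07]{Pau07} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

\bibitem[Siu98]{Siu98} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibitem[SV86]{SV86} K.-O.~St\"ohr and J.~F.~Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. \textbf{52} (1986).

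\end{thebibliography}
\end{document}
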